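\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Low-distortion embeddings of planar graphs into non-superreflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every finite planar graph with arbitrary positive edge lengths embeds into every non-superreflexive Banach space with distortion bounded by an absolute constant. The case of series-parallel graphs answers a question of Johnson and Schechtman (2009). The case of the space $\ell_1$ is the recently proved Planar Conjecture, of which we obtain a new proof. The result extends to graphs which have bounded genus after the deletion of a bounded number of vertices. The proof combines equal-signs-additive sequences with repeated interpolation by partitions of unity that are almost flat away from simple sets.
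\end{abstract}

{\small\noindent{\bf Keywords:} bilipschitz embedding; equal-signs-additive sequence; planar graph; superreflexive Banach space}

\section{Introduction}

Which finite metric spaces embed with small distortion into \emph{all} non-superreflexive Banach spaces? They must embed well into $\ell_1$. An embedding into $\ell_1$ does not settle the question, however, since James \cite{Jam78} constructed a nonreflexive space of type $2$, and such a space does not contain the spaces $\ell_1^n$ uniformly. The aim of this paper is to show that all planar metrics have this property (Theorem~\ref{T:main}).

The question belongs to the Ribe program, through the following notion.

\begin{definition}[\cite{Ost13}]
A family of metric spaces is a set of \emph{test-spaces for superreflexivity} if the Banach spaces into which it embeds with uniformly bounded distortions are exactly the non-superreflexive ones.
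\end{definition}

The first examples were binary trees (Bourgain \cite{Bou86}) and diamond and Laakso graphs (Johnson and Schechtman \cite{JS09}). Their embeddings come from maps into $\ell_1$ on whose images the $\ell_1$-norm and the summing norm give equivalent distances. Ostrovskii and Randrianantoanina \cite{OR17} showed that this method gives no uniform bound for diamonds of arbitrary finite branching. They embedded these graphs by using random signs and the equal-signs-additive (ESA) sequences of Brunel and Sucheston \cite{BS75,BS76}. Later examples include the families generated by a bundle graph \cite{Swi18}, lamplighter groups \cite{OR19}, and graphs approximating Laakso spaces \cite{BW25}. All of these have a special recursive or algebraic structure. The following problems ask about classes of graphs with arbitrary edge lengths.

\begin{problem}[{\cite[Remark 6]{JS09}, \cite{OR17}}]\label{P:JS}
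Do series-parallel graphs embed with uniformly bounded distortions into each non-superreflexive space?
\end{problem}

\begin{problem}[\cite{OR17}]\label{P:OR}
Can a class of graphs with an excluded minor fail to embed with uniformly bounded distortions into some non-superreflexive space?
\end{problem}

Unless stated otherwise, graphs are finite and connected, have positive edge lengths, and carry the shortest path metric. Our main result is the following.

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that every planar graph embeds into every non-superreflexive Banach space with distortion at most $C$.
\end{theorem}

Series-parallel graphs are planar, so Problem~\ref{P:JS} has a positive answer. The theorem extends as follows.

\begin{theorem}\label{T:genus}
For all integers $g,k\ge0$ there is $C(g,k)$ with the following property. If a graph has Euler genus at most $g$ after the deletion of at most $k$ vertices, then it embeds into every non-superreflexive Banach space with distortion at most $C(g,k)$.
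\end{theorem}

\begin{corollary}\label{C:main}
\begin{enumerate}
\item[(a)] For fixed $g$ and $k$, the graphs of Theorem~\ref{T:genus} are test-spaces for superreflexivity.
\item[(b)] There is a Banach space of type $2$ into which all planar graphs embed with uniformly bounded distortions.
\item[(c)] Every infinite connected locally finite planar graph with unit edge lengths admits a bilipschitz embedding into every non-superreflexive space.
\end{enumerate}
\end{corollary}

Part (a) follows by combining the theorems with \cite{Bou86}, and (b) by combining them with \cite{Jam78}. For (c) we use the theorem of \cite{Ost12}: a locally finite metric space embeds into a Banach space whenever its finite subsets do so with uniformly bounded distortions.

We now describe the method. We construct a random map into $L_1[0,1]$ which is always Lipschitz, and which separates each pair of points in the summing norm on average. ESA sequences transfer such a map to any non-superreflexive space. Separating pairs at one scale is easy. The difficulty is to keep the Lipschitz constants of the different scales from adding up.

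At each step we replace the current map by an interpolant built from a partition of unity. This may multiply the Lipschitz constant by a fixed factor. We choose the partition to be almost flat away from a ``steep'' set which we already know how to embed. On the steep set the construction stops, so the factor is paid only once. Away from it the Lipschitz constant drops, which makes room for the next step. We use this idea twice. In Section~\ref{S:fence} it treats an ordered family of geodesics, and flatness is required only across the geodesics. In Section~\ref{S:planar} it treats planar graphs, and the steep sets are the unions of paths studied in Section~\ref{S:tight}.

For the space $\ell_1$, Theorem~\ref{T:main} is the Planar Conjecture discussed by Gupta, Newman, Rabinovich, and Sinclair \cite{GNRS04}, who proved it for series-parallel graphs. It was proved in 2026 in \cite{OAI1}. Together with the companion paper \cite{OAI2} on bounded treewidth, that work also gives $\ell_1$-embeddings of almost-embeddable graphs. These are the closest earlier results. They concern the target $L_1$, and we do not use them. Our Section~\ref{S:fence} shares with \cite{OAI1} the use of a height function, of vertical columns, and of mean zero perturbations which preserve vertical lengths. Monotone constructions of this kind go back to Cheeger and Kleiner \cite{CK13} and Sidiropoulos \cite{Sid13}. Other borrowed ideas are credited where they occur.

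We do not settle Problem~\ref{P:OR} for an arbitrary excluded minor: our argument does not treat vortices or clique-sums. No attempt is made to optimize constants.

\section{Preliminaries}

A \emph{metric graph} is a graph whose edges are regarded as segments, with the path metric on all their points. We subdivide edges without comment. Thus each closed connected subset is a subgraph, and contracting it to a point preserves planarity.

Distinct points of a metric space may be at distance zero. Balls $B(x,r)$ are open. A \emph{gauge} is a nonnegative $1$-Lipschitz function. We write
\[F[x,y]=F(x)-F(y),\]
and $\delta$ always means $d(x,y)$. The letter $C$ denotes absolute constants which may change from line to line; $C_\beta$ and $C_q$ depend only on the subscript.

\subsection{ESA sequences and random factorization}

\begin{theorem}[{\cite{BS75,BS76}; see \cite[Section 2.1]{OR17}}]\label{T:BS}
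If $X$ is not superreflexive, then a space with a basis $(v_i)$ of the following kind is finitely representable in $X$. The norm of a finite sum $\sum a_iv_i$ is unchanged when zeros are inserted into $(a_i)$, and it does not increase when two consecutive coefficients are replaced by their sum.
\end{theorem}

In particular, deleting a block of consecutive coefficients with sum zero does not increase the norm.

For $v\in L_1[0,1]$ let $\|v\|_s=\sup_I|\int_Iv|$, where $I$ runs over intervals. Let $\Omega=\{-1,1\}^{\mathbb N}$ with the usual probability measure. On $E=L_\infty(\Omega;L_1[0,1])$ we use the norms
\[\|u\|=\operatorname*{ess\,sup}_\omega\|u(\omega)\|_1,\qquad \|u\|_*=\mathbb E\|u(\omega)\|_s\le\|u\|.\]
The \emph{direct sum} of countably many elements is formed by copying them onto fixed disjoint subintervals of $[0,1]$, by increasing affine changes of variable normalized to preserve integrals. Thus
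\[\Big\|\bigoplus u_j\Big\|\le\sum\|u_j\|,\qquad \Big\|\bigoplus u_j\Big\|_*\ge\sup\|u_j\|_*.\]
We identify real numbers with constant functions, and $\R^m$ with direct sums of $m$ numbers placed from left to right. Splitting $\Omega$ into $N$ parts of equal measure, we can also form the \emph{mixture} $u$ of $u_1,\dots,u_N$. It satisfies $\|u\|=\max\|u_j\|$ and $\|u\|_*=\frac1N\sum\|u_j\|_*$.

\begin{definition}
Let $D\ge1$. A metric space is \emph{$D$-factorable} if each finite subset $S$ admits a map $f:S\to E$ with
\[\|f[x,y]\|\le d(x,y)\le D\|f[x,y]\|_*\qquad(x,y\in S).\]
\end{definition}

The next lemma is an abstract form of the block construction of \cite{OR17}.

\begin{lemma}\label{L:transfer}
A finite $D$-factorable space embeds into every non-superreflexive space with distortion at most $33D$.
\end{lemma}

\begin{proof}
Let $f$ be as in the definition. By the law of large numbers there are $\omega_1,\dots,\omega_N$ such that, for each pair $x,y$, the functions $f[x,y](\omega_n)$ have $L_1$-norms at most $\delta$, and their norms $\|\cdot\|_s$ average at least $\delta/(2D)$. For each pair and each $n$, mark a point $t$ at which $|\int_0^tf[x,y](\omega_n)|$ is largest. The marked points divide $[0,1]$ into intervals $I_1,\dots,I_m$. To a function $v$ assign the block
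\[\Big(\int_{I_1}v,\ \dots,\ \int_{I_m}v,\ -\int_0^1v\Big).\]
In the space of Theorem~\ref{T:BS}, let $T(x)$ be the vector whose coefficients are the blocks of $f(x)(\omega_1),\dots,f(x)(\omega_N)$, written in succession. Put $w_n=v_{2n-1}-v_{2n}$ and $a=\|w_1+\dots+w_N\|$.

Each block of $T[x,y]$ has sum zero and $\ell_1$-norm at most $2\delta$. So it is $\delta$ times a convex combination of vectors $v_i-v_j$ from that block, with $i=j$ allowed. By convexity, $\|T[x,y]\|\le\delta\max\|\sum\sigma_nw_n\|$, where $\sigma_n\in\{0,\pm1\}$. Separating the positive terms from the negative ones gives $\|T[x,y]\|\le2a\delta$.

Merging the coefficients on each side of the marked points gives $\|T[x,y]\|\ge\|\sum c_nw_n\|$ with $\sum|c_n|\ge N\delta/(4D)$. After deleting the terms of one sign, we may assume that $c_n\ge0$ and $\sum c_n\ge N\delta/(8D)$. A cyclic shift of $(c_n)$ at most doubles the norm, as one sees by splitting the sum in two. Averaging all cyclic shifts gives $2\|T[x,y]\|\ge a\delta/(8D)$. Thus $T$ has distortion at most $32D$, and finite representability completes the proof.
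\end{proof}

\subsection{An iteration lemma}

\begin{lemma}\label{L:iter}
Let $Y$ be a metric space, $o\in Y$, $S\subset Y$ finite, and $K\ge2$. Suppose that certain pairs $(F,\rho)$, with $F:Y\to E$ and $\rho$ a gauge, are called admissible, and that $(F_0,d(\cdot,o))$ is admissible for some $1$-Lipschitz $F_0$. Suppose that for each admissible $(F,\rho)$ there are a map $F^+$ and a gauge $\tau\le\rho$ such that $(F^+,\kappa\tau)$ is admissible for all $\kappa\in(0,1]$, and for $x,y\in S$:
\begin{enumerate}
\item[\rm(I1)] $\|F^+(x)-F(x)\|\le K\rho(x)$;
\item[\rm(I2)] $\|F^+[x,y]\|\le K\delta$ if $K\delta\le\rho(x)$;
\item[\rm(I3)] $\|F^+[x,y]\|_*\ge\min\{\delta,\rho(x)\}/K$ if $\delta\ge K\tau(x)$.
\end{enumerate}
Then $S$ is $112K^6$-factorable.
\end{lemma}

\begin{proof}
Take $\kappa=1/(8K^2)$. Start with $F_0$ and $\rho_0=d(\cdot,o)$, and put $F_{n+1}=F_n^+$ and $\rho_{n+1}=\kappa\tau_n$. By (I1), the maps $F_n$ converge on $S$ to a map $F$ with
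\begin{equation}\label{E:tail}
\|F(x)-F_n(x)\|\le2K\rho_n(x).
\end{equation}
Let $\delta>0$, and take the first $n$ with $\rho_n(x)<K\delta$. Then $\|F_n[x,y]\|\le K\delta$, either because $n=0$ or by (I2). Also $\rho_n(y)<(K+1)\delta$. So \eqref{E:tail} gives $\|F[x,y]\|\le7K^2\delta$.

For the lower bound put $a_n=\max\{\rho_n(x),\rho_n(y)\}$ and $b_n=\max\{\tau_n(x),\tau_n(y)\}$. Take the first $n$ with $Kb_n\le\delta$, and let $m=\min\{\delta,a_n\}$. Then $m\ge b_n$. Moreover $m\ge\kappa\delta/K$, since $a_0\ge\delta/2$, and $a_n=\kappa b_{n-1}$ for $n\ge1$. By (I3) and \eqref{E:tail},
\[\|F[x,y]\|_*\ge\frac mK-4K\kappa b_n\ge\frac m{2K}\ge\frac\delta{16K^4}.\qedhere\]
\end{proof}

\subsection{Partitions of unity}\label{S:PU}

\begin{definition}
Let $\beta\ge3$. A \emph{$\beta$-system} on $Y$ consists, for each $r\in2^\Z$, of a countable family of functions $\ph:Y\to[0,1]$, called \emph{bumps of radius} $r_\ph=r$. With $U_\ph=\{\ph>0\}$, we require:
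\begin{itemize}
\item at each point, some bump of radius $r$ equals $1$;
\item $\ph$ is $\beta/r$-Lipschitz and $\diam U_\ph\le\beta r$;
\item each ball of radius $r$ meets $U_\ph$ for at most $\beta$ bumps of radius $r$.
\end{itemize}
\end{definition}

We need the fact that weighted graphs with an excluded minor have bounded Assouad--Nagata dimension. It originates in \cite{KPR93}.

\begin{theorem}[see \cite{Liu23,Dis23}]\label{T:cover}
For each $q$ there is $\beta\ge3$ with the following property. For every $r>0$, each metric graph with no $K_q$ minor has a finite cover by subgraphs $A$, not necessarily connected, such that $\diam A\le(\beta-2)r$ and each ball of radius $2r$ meets at most $\beta$ of them.
\end{theorem}

The cited papers cover the vertex set. To get this form, subdivide the edges to length at most $r$ and add to each set of vertices its incident edges. The functions $\max\{0,1-\dist(\cdot,A)/r\}$ form a $\beta$-system on the graph and on each of its subsets.

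Now fix a $\beta$-system on $Y$ and a $\frac1{2\beta+2}$-Lipschitz function $\lambda:Y\to[0,\infty)$. The \emph{Whitney family} $\W$ consists of the bumps $\ph$ for which some point $z_\ph\in U_\ph$ satisfies $r_\ph\le\lambda(z_\ph)<2r_\ph$. We fix these points and put
\[\W(x)=\{\ph\in\W:\dist(x,U_\ph)<r_\ph\},\qquad B_x=B(x,\lambda(x)/10).\]
For $\ph\in\W(x)$ we have $d(x,z_\ph)<(\beta+1)r_\ph$, and so $|\lambda(x)-\lambda(z_\ph)|<r_\ph/2$. Hence
\begin{equation}\label{E:W}
\tfrac25\lambda(x)<r_\ph<2\lambda(x),\qquad d(x,z_\ph)<(2\beta+2)\lambda(x),\qquad |\W(x)|\le3\beta.
\end{equation}
If $\lambda(x)=0$, then $\W(x)$ is empty. If $\lambda(x)>0$, then some member of $\W(x)$ equals $1$ at $x$. So the functions $\psi_\ph=\ph/\sum_{\ph'\in\W}\ph'$ form a partition of unity on $\{\lambda>0\}$.

Let $\chi_\ph$ be the truncation of $2-4\dist(\cdot,U_\ph)/r_\ph$ to $[0,1]$. If $\chi_\ph(y)>0$ for some $y\in B_x$, then $r_\ph>\frac25\lambda(y)>\lambda(x)/5$, and so $\ph\in\W(x)$. Thus only members of $\W(x)$ contribute on $B_x$. For $y,y'\in B_x$ it follows that
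\begin{equation}\label{E:psi}
|\psi_\ph[y,y']|\le C_\beta\max_{\ph'\in\W(x)}|\ph'[y,y']|\le C_\beta\,\frac{d(y,y')}{\lambda(x)}.
\end{equation}

Given a $1$-Lipschitz map $f_\ph:\{\chi_\ph>0\}\to E$, define on all of $Y$
\[G_\ph=r_\ph\chi_\ph\ \oplus\ \chi_\ph\cdot\big(f_\ph-f_\ph(z_\ph)\big).\]
This map is $C_\beta$-Lipschitz, and $\|G_\ph\|\le C_\beta r_\ph$. If $\chi_\ph(x)=1$, then
\begin{equation}\label{E:G}
\|G_\ph[x,y]\|_*\ge\begin{cases}r_\ph&\text{if }\chi_\ph(y)=0,\\ \|f_\ph[x,y]\|_*/(\beta+2)&\text{if }\chi_\ph(y)>0.\end{cases}
\end{equation}
Indeed, in the second case the two components of $G_\ph[x,y]$ are $r_\ph(1-\chi_\ph(y))$ and $f_\ph[x,y]+(1-\chi_\ph(y))f_\ph[y,z_\ph]$, and $\|f_\ph[y,z_\ph]\|\le(\beta+1)r_\ph$.

In the next lemma one should think of $e_\ph$ as the distance to the steep set of $\ph$.

\begin{lemma}\label{L:step}
Let $S\subset Y$ and $\Lambda\ge1$. Suppose that each $\ph\in\W$ has a gauge $e_\ph$ and a $1$-Lipschitz map $f_\ph:Y\to E$ such that
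\begin{equation}\label{E:sep}
\|f_\ph[x,y]\|_*\ge\delta/\Lambda\quad\text{whenever }x,y\in S\text{ and }\delta\ge\Lambda e_\ph(x).
\end{equation}
Then there are a gauge $\tau\le\lambda/10$ and a constant $K_0=K_0(\beta,\Lambda)$ such that:
\begin{enumerate}
\item[\rm(a)] for $x\in Y$ and $\ph\in\W$, either $\ph$ vanishes on $B(x,\tau(x))$ or $\tau(x)\le e_\ph(x)$;
\item[\rm(b)] if $x,y\in S$, $\lambda(x)>0$, $\delta>0$, and $\delta\ge K_0\tau(x)$, then some $\ph\in\W$ satisfies $\|G_\ph[x,y]\|_*\ge\min\{\delta,\lambda(x)\}/K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K_0=40(\beta+2)\Lambda$ and
\[\tau(x)=\min\Big\{\frac{\lambda(x)}{10},\ \inf_{\ph\in\W}\max\{e_\ph(x),\dist(x,U_\ph)\}\Big\}.\]
Then (a) is clear. If $\delta\ge(2\beta+2)\lambda(x)$, take $\ph\in\W(x)$ with $\ph(x)=1$. Then $\chi_\ph(y)=0$, and \eqref{E:G} applies. Otherwise $\tau(x)<2\delta/K_0<\lambda(x)/10$. So for some $\ph$ both $e_\ph(x)$ and $\dist(x,U_\ph)$ are less than $2\delta/K_0$. The set $U_\ph$ meets $B_x$, hence $\ph\in\W(x)$ and $\dist(x,U_\ph)<r_\ph/4$. Thus $\chi_\ph(x)=1$, and (b) follows from \eqref{E:G} and \eqref{E:sep}.
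\end{proof}

The following gluing statements are Whitney-type arguments; compare \cite{LS05,LN05,Seo11}.

\begin{lemma}\label{L:glue}
Let $M$ be a metric graph with no $K_q$ minor.
\begin{enumerate}
\item[\rm(a)] Let $\rho$ be a gauge on a finite set $S\subset M$ such that $S\cap B(x,\rho(x))$ is $D$-factorable for all $x\in S$. Then some $1$-Lipschitz $f:S\to E$ satisfies $\|f[x,y]\|_*\ge\min\{\delta,\rho(x)\}/(C_qD)$.
\item[\rm(b)] If $Z\subset M$ is finite, nonempty, and $D$-factorable, then some $1$-Lipschitz $f:M\to E$ satisfies $\|f[x,y]\|_*\ge\delta/(C_qD)$ whenever $\delta\ge C_qD\dist(x,Z)$.
\item[\rm(c)] If a nonempty closed set $Z\subset M$ and all balls $B(x,\dist(x,Z)/3)$ are $D$-factorable, then $M$ is $C_qD^2$-factorable.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $Y=S$ and $\lambda=\rho/(2\beta+2)$. The set $\{\chi_\ph>0\}$ lies in $B(z_\ph,\rho(z_\ph))$. Let $f_\ph$ witness that it is $D$-factorable. By \eqref{E:W} and \eqref{E:G}, a multiple of $\bigoplus G_\ph$ has the required properties.

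(b) Let $g:Z\to E$ witness factorability. Take $Y=M$, $a=\dist(\cdot,Z)$, and $\lambda=a/(2\beta+2)$. Let $p(x)$ be a point of $Z$ nearest to $x$, and put $g=\sum\psi_\ph\, g(p(z_\ph))$ outside $Z$. For $\ph\in\W(x)$ we have $d(p(z_\ph),p(x))\le4a(x)$. Hence $\|g[x,p(x)]\|\le4a(x)$, and $g$ is $C_q$-Lipschitz on $B_x$ by \eqref{E:psi}. If $y\notin B_x$, then $a(x),a(y)\le C_q\delta$. So $g$ is $C_q$-Lipschitz on $M$. Comparing $x,y$ with $p(x),p(y)$, we get
\[\|g[x,y]\|_*\ge\delta/D-5a(x)-5a(y)\ge\delta/D-10a(x)-5|a[x,y]|.\]
Let $f$ be a multiple of $g\oplus a$.

(c) Given a finite set $S$, apply (b) to points of $Z$ nearest to the points of $S$. Apply (a) with $\rho=\dist(\cdot,Z)/3$, and take half the direct sum of the two maps.
\end{proof}

\section{Embedding ordered families of geodesics}\label{S:fence}

\begin{definition}
Let $d$ be a metric on $Y=\R\times\{1,\dots,n\}$. Define the \emph{height} $h(s,i)=s$, and put $\ell_s(i,j)=d((s,i),(s,j))$. We call $Y$ a \emph{fence} if:
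\begin{enumerate}
\item[(F1)] $h$ is $1$-Lipschitz and $d((s,i),(t,i))=|s-t|$;
\item[(F2)] $\ell_s(j,k)\le\ell_s(i,l)$ whenever $i\le j\le k\le l$.
\end{enumerate}
The lines $\R\times\{i\}$ are its \emph{columns}.
\end{definition}

\begin{proposition}\label{P:fence}
All fences are $D_1$-factorable, for an absolute constant $D_1$.
\end{proposition}

\subsection{Warmup: midpoints of a density}

A \emph{density} is an element $\mu\in E$ with $\mu\ge0$ and $\int_0^1\mu=1$ almost surely. Put $m(t)=\int_0^t\mu$ and $\nu(\mu)=(1-2m)\mu$. Since $\int_0^t\nu(\mu)=m(t)-m(t)^2$, we have almost surely
\begin{equation}\label{E:nu}
|\nu(\mu)|\le\mu,\qquad\int_0^1\nu(\mu)=0,\qquad\|\nu(\mu)\|_s=\tfrac14.
\end{equation}
Here and below, inequalities between elements of $E$ hold almost everywhere on $\Omega\times[0,1]$.

If $\xi_j$ are new independent signs, the points $\mu/2+\xi_j\nu(\mu)/4$ are metric midpoints between $0$ and $\mu$. They are well separated in $\|\cdot\|_*$, and each of the resulting increments is again half a density. This is the mechanism of \cite{OR17} for diamonds. For a fence we keep the map locally close to $h\mu$ plus a constant, and perturb it in the direction $\nu(\mu)$.

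\subsection{Bumps which are almost flat horizontally}

The next construction is a variant of F.~Riesz's rising sun argument.

\begin{lemma}\label{L:sun}
Let $0<\ep<1$. Every fence $Y$ has a $12$-system with the following property. Each bump $\ph$ has a gauge $e_\ph$ and a $1$-Lipschitz map $f_\ph:Y\to\R^5$ which satisfy \eqref{E:sep} with $S=Y$ and $\Lambda=5000/\ep$, and
\begin{equation}\label{E:flat}
|\ph[y,y']|\le\ep\, d(y,y')/r_\ph\quad\text{if }y,y'\in B(x,e_\ph(x))\text{ and }h(y)=h(y').
\end{equation}
\end{lemma}

\begin{proof}
For a column $a$ define
\[u_a(s,i)=\sgn(i-a)\max_j\big(\ell_s(a,j)+\ep\ell_s(j,i)\big),\qquad \eta_a(s,i)=|u_a(s,i)|-\ell_s(a,i),\]
where $j$ runs between $a$ and $i$ inclusive. By (F2), $0\le\eta_a(s,i)\le\ep\ell_s(a,i)$. We claim that for points $y,y'$ of equal height, with $l=d(y,y')$,
\begin{gather}
\ep l-\max\{\eta_a(y),\eta_a(y')\}\le|u_a[y,y']|\le4l,\label{E:u1}\\
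|u_a[y,y']|\le\ep l\quad\text{if }l<\min\{\eta_a(y),\eta_a(y')\}.\label{E:u2}
\end{gather}
Let $i<k$ be their columns, and omit $s$ and the subscript $a$. If $i<a<k$, then $l\le u(k)-u(i)\le4l$ and $\eta(k)\le\ep l$, so both claims hold.

By symmetry it remains to consider $a\le i<k$. Then $u(k)\ge u(i)$ by (F2). Taking $j=i$ gives $u(k)\ge u(i)-\eta(i)+\ep l$. Now let $j$ attain the maximum for $u(k)$. If $j\le i$, then $u(k)\le u(i)+\ep l$. If $j>i$, then $u(k)\le\ell(a,k)+\ep l$, so $\eta(k)\le\ep l$ and $u(k)\le u(i)+2l$. This proves the claims.

By (F1), $|\ell_s-\ell_t|\le2|s-t|$ and $\ell_s(i,k)\le2d((s,i),(t,k))$. It follows that $u_a$ is $12$-Lipschitz and $\eta_a$ is $18$-Lipschitz. For arbitrary $x,y$, move $y$ along its column to the height of $x$ and apply \eqref{E:u1}. This gives
\begin{equation}\label{E:u3}
|u_a[x,y]|+|\eta_a[x,y]|+31|h[x,y]|\ge\ep\delta-\eta_a(x).
\end{equation}

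Fix $r$ and $s\in r\Z$. Divide $\{1,\dots,n\}$ greedily into consecutive intervals $[a,b]$ with $\ell_s(a,b)\le6r$, and with $\ell_s(a,b+1)>6r$ unless $b=n$. To the \emph{row} $\{s\}\times[a,b]$ assign the bump
\[\ph=\max\Big\{0,\ \min\Big\{1,\ 2-\frac{2|h-s|}r,\ 1+\frac{u_a}r,\ 1-\frac{u_b}r\Big\}\Big\}.\]
It is $12/r$-Lipschitz and equals $1$ on $[s-r/2,s+r/2]\times[a,b]$. The set $U_\ph$ lies within $2r$ of the row, so its diameter is at most $10r$. If $U_\ph$ meets $B(x,r)$, then $|s-h(x)|<2r$ and the row is within $3r$ of $x$. For each $s$ at most two rows are this close to $x$, since otherwise (F2) would give $\ell_s(a,b+1)\le6r$ for a middle row. So we have a $12$-system.

Put $e_\ph=\min\{\eta_a,\eta_b\}/20$ and $f_\ph=(h,u_a,\eta_a,u_b,\eta_b)/61$. Then \eqref{E:sep} follows from \eqref{E:u3}. On $B(x,e_\ph(x))$ both $\eta_a$ and $\eta_b$ exceed $2e_\ph(x)$, so \eqref{E:flat} follows from \eqref{E:u2}.
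\end{proof}

\subsection{Definition of the map}

We prove Proposition~\ref{P:fence} by Lemma~\ref{L:iter}. Let $\theta>0$ be a small absolute constant, and put $\ep=\theta^2$. In the rest of this section the constants $C$ do not depend on $\theta$.

Call $(F,\rho)$ \emph{admissible} if the following three conditions hold. First, $\int_0^1F(x)=h(x)$ for all $x$. Second, there is an infinite set of \emph{unused} coordinates of $\Omega$, on which no value of $F$ depends. Third, for each $x$ with $\rho(x)>0$ there is a density $\mu$ such that, for $y,y'\in B(x,\rho(x))$,
\begin{align}
\big|F[y,y']-h[y,y']\mu\big|&\le\tfrac12d(y,y')\mu,\label{E:A1}\\
|F[y,y']|&\le\ep\,d(y,y')\mu\quad\text{if }h(y)=h(y').\label{E:A2}
\end{align}
The map $F_0=h$ is admissible with every gauge.

Let $(F,\rho)$ be admissible, and put $\lambda=\theta^2\rho$. Use the bumps of Lemma~\ref{L:sun}, and take $\W$, $\psi_\ph$, $G_\ph$, and $\tau$ from Section~\ref{S:PU}. Each $G_\ph$ has six real coordinates $G_{\ph,j}$.

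We smooth $F$ along the columns. For $z=(s,i)$ with $\rho(z)>0$, put $R_z=\theta\rho(z)$ and
\begin{gather*}
\Phi_z(t)=\frac12\int_{-1}^1F(t+R_zv,i)\,dv,\qquad \mu_z=\Phi_z'(s)=\frac{F(s+R_z,i)-F(s-R_z,i)}{2R_z},\\
L_z(y)=\Phi_z(s)+(h(y)-s)\mu_z.
\end{gather*}
We use $\Phi_z(t)$ only for $|t-s|\le R_z$. By \eqref{E:A1} and the first condition, $\mu_z$ is a density and $\int_0^1L_z(y)=h(y)$. Write $L_\ph=L_{z_\ph}$, $\mu_\ph=\mu_{z_\ph}$, and $\nu_\ph=\nu(\mu_\ph)$. Choose distinct unused coordinates $\xi_{\ph,j}$, leaving infinitely many others. Define $F^+=F$ on $\{\rho=0\}$, and elsewhere
\begin{equation}\label{E:Fplus}
F^+=\sum_{\ph\in\W}\psi_\ph L_\ph+\theta\ep\sum_{\ph\in\W}\sum_{j=1}^6\xi_{\ph,j}\,G_{\ph,j}\,\nu_\ph.
\end{equation}
By \eqref{E:nu}, $F^+$ satisfies the first two conditions of admissibility.

\subsection{Estimates for the distortion}

Fix $x$ with $\rho(x)>0$, and let $\mu$ be the density in \eqref{E:A1} and \eqref{E:A2}. Write $\lambda=\lambda(x)$ and $R=R_x=\lambda/\theta$. By \eqref{E:A1}, $\mu/2\le\mu_x\le3\mu/2$.

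\begin{lemma}\label{L:compare}
For $\ph\in\W(x)$ and $y\in B_x$,
\[|\mu_\ph-\mu_x|\le C\theta\mu,\qquad|L_\ph(y)-L_x(y)|\le C\theta\lambda\mu.\]
\end{lemma}

\begin{proof}
Let $z=z_\ph$. By \eqref{E:W}, $d(x,z)\le26\lambda$, and so $|R_z-R|\le26\theta\lambda$. For small $\theta$, all points used below lie in $B(x,\rho(x))$, where $|F[y,y']|\le2d(y,y')\mu$. We pass from $L_z$ to $L_x$ in three steps.

First replace $R_z$ by $R$. The values of $F$ in the definition change by at most $C\theta\lambda\mu$. So the average changes by at most $C\theta\lambda\mu$, and the slope by at most $C\theta\lambda\mu/R\le C\theta\mu$.

Next replace the column of $z$ by that of $x$. At heights within $R$ of $h(z)$, these columns are at distance at most $52\lambda+2R\le3R$. By \eqref{E:A2}, the values of $F$ change by at most $3\ep R\mu=3\theta\lambda\mu$, with the same consequences.

We are left with the tangent lines to $\Phi_x$ at $h(z)$ and at $h(x)$. We have $|\Phi_x'(t)-\Phi_x'(t')|\le2|t-t'|\mu/R$. So their slopes differ by at most $C\theta\mu$, and their values at $h(y)$ differ by at most $C\lambda^2\mu/R=C\theta\lambda\mu$.
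\end{proof}

For $y,y'\in B_x$, formula \eqref{E:Fplus} gives
\begin{align*}
F^+[y,y']-h[y,y']\mu_x={}&\sum_\ph\psi_\ph[y,y']\,(L_\ph-L_x)(y)+h[y,y']\sum_\ph\psi_\ph(y')(\mu_\ph-\mu_x)\\
&+\theta\ep\sum_{\ph,j}\xi_{\ph,j}\,G_{\ph,j}[y,y']\,\nu_\ph,
\end{align*}
where $\ph$ runs over $\W(x)$. By \eqref{E:psi} and Lemma~\ref{L:compare}, the right side has modulus at most $C\theta\,d(y,y')\mu_x$.

Suppose in addition that $y,y'\in B(x,\tau(x))$ have equal heights. Then the second sum drops out. By Lemma~\ref{L:step}(a), \eqref{E:flat}, and \eqref{E:psi}, we have $|\psi_\ph[y,y']|\le C\ep\,d(y,y')/\lambda$. The bound therefore improves to $C\theta\ep\,d(y,y')\mu_x$.

Fix $\theta$ so that $C\theta\le1/2$. Then $F^+$ satisfies \eqref{E:A1} and \eqref{E:A2} on $B(x,\tau(x))$ with the density $\mu_x$. Hence $(F^+,\kappa\tau)$ is admissible for $0<\kappa\le1$.

We have also shown that $F^+$ is $\frac32$-Lipschitz on $B_x$, which gives (I2). Condition (I1) follows from $\|F^+(x)-L_x(x)\|\le C\theta\lambda$ and $\|L_x(x)-F(x)\|\le2R$. Finally, for any $y$, average over the single sign $\xi_{\ph,j}$ and use \eqref{E:nu} to get
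\[\|F^+[x,y]\|_*\ge\tfrac14\theta\ep\,|G_{\ph,j}[x,y]|.\]
With Lemma~\ref{L:step}(b), this gives (I3). The three conditions are trivial when $\rho(x)=0$. They hold with an absolute constant $K$, so Proposition~\ref{P:fence} is proved.\qed

\section{Embedding paths which cross a disc}\label{S:tight}

A set $P$ of leaves of a metric graph $N$ is \emph{cofacial} if adding a new vertex adjacent to all points of $P$ gives a planar graph. For a $1$-Lipschitz function $u$ on $N$, a nonconstant path is \emph{$u$-tight} if $u$ increases along it at unit speed.

\begin{proposition}\label{P:tight}
There is an absolute constant $D_2$ such that, if $P$ is cofacial, then the union of all $u$-tight paths with both ends in $P$ is $D_2$-factorable.
\end{proposition}

Near a given point these paths either form a fence or branch. At a branching we use distances to $P$. The first lemma is the familiar noncrossing property of distances to one face; compare \cite{OS81}.

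\begin{lemma}\label{L:face}
If $P$ is cofacial, then there is a $5$-Lipschitz map $g:N\to E$ with
\[\|g[x,y]\|_*\ge\max_{p\in P}|d(x,p)-d(y,p)|.\]
In particular, metric trees are $5$-factorable.
\end{lemma}

\begin{proof}
List $P$ as $p_1,\dots,p_m$ in the cyclic order around the new vertex. Let $g(x)\in\R^m$ be the vector whose partial sums are $d(x,p_1),\dots,d(x,p_m)$. The lower bound is clear.

Put $v=d(x,\cdot)-d(y,\cdot)$, so that $|v|\le\delta$. The function $v$ does not decrease along a geodesic towards $y$, and does not increase along a geodesic towards $x$. So the disjoint sets $\{v>c\}$ and $\{v<c\}$ are path connected. By the Jordan curve theorem they cannot alternate on four points of $P$. Thus the sequence $(v(p_j))$ crosses almost every level at most twice, and its total variation is at most $4\delta$. Hence $\|g[x,y]\|\le5\delta$.

For a finite subset of a tree, attach a leaf at each of its points and let $P$ consist of these leaves.
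\end{proof}

\begin{lemma}\label{L:order}
Let $a\ne b$ be points of a metric graph $H$ which remains planar when an edge $\alpha$ joining them is added. Then the union of all geodesics from $a$ to $b$ in $H$ is isometric to a subset of a fence.
\end{lemma}

\begin{proof}
Draw $H\cup\alpha$ on the sphere. Each geodesic $\gamma$ from $a$ to $b$ forms a Jordan curve with $\alpha$. Its two open sides are the left and the right one, as seen from $\alpha$. Order the geodesics by inclusion of their left sides, and take a maximal chain $\gamma_1<\dots<\gamma_n$.

Suppose that some geodesic is not covered by the $\gamma_i$. Take a maximal open subarc of it which avoids them. For some $0\le j\le n$, this arc lies to the right of $\gamma_1,\dots,\gamma_j$ and to the left of the others. Its ends lie on $\gamma_j\cup\gamma_{j+1}$, where a curve is omitted if $j=0$ or $j=n$. Continue the arc along these curves back to $a$ and on to $b$. All geodesics are parametrized by the distance from $a$, so the result is a geodesic. It avoids the left side of $\gamma_j$ and the right side of $\gamma_{j+1}$. It can therefore be inserted into the chain, a contradiction.

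Attach rays at $a$ and $b$, and extend each $\gamma_i$ along them to a geodesic line. Give $\R\times\{1,\dots,n\}$ the metric $d(\gamma_i(s),\gamma_j(t))$. Then (F1) holds. If $i\le j\le k$, a geodesic from $\gamma_i(s)$ to $\gamma_k(s)$ meets $\gamma_j$, say at $\gamma_j(t)$. Hence
\[\ell_s(i,k)\ge d(\gamma_i(s),\gamma_j(t))+|s-t|\ge\ell_s(i,j).\]
Likewise $\ell_s(i,k)\ge\ell_s(j,k)$. This proves (F2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tight}]
Let $S$ be a finite subset of the union. For $x\in S$ choose a $u$-tight path $\gamma_x$ through $x$ with ends in $P$. Call its ends \emph{upper} and \emph{lower} according to the value of $u$. Lengthen the edges at these leaves, extending $u$ with unit slope. We may thus assume that $u>\max_Su+2\diam S$ at all upper ends, and $u<\min_Su-2\diam S$ at all lower ends.

Call $t\in(0,\diam S]$ \emph{regular} at $x\in S$ if the paths $\gamma_z$, for $z\in S\cap B(x,t)$, have all their upper ends in one component of $\{u\ge u(x)+2t\}$, and all their lower ends in one component of $\{u\le u(x)-2t\}$. In this case every positive $t'\le t-d(x,x')$ is regular at $x'$. So the supremum $e(x)$ of the regular values at $x$, taken to be $0$ if there are none, is a gauge on $S$.

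\smallskip
\noindent{\bf Case 1: pairs with $\delta\le15e(x)$.} Let $t$ be regular at $x$. Contract the lower component to a point $a$ and the upper one to a point $b$. The truncation of $u$ to $[u(x)-2t,u(x)+2t]$ is $1$-Lipschitz on the resulting graph. So for $z\in S\cap B(x,t)$, the path $\gamma_z$ becomes a geodesic of length $4t$ from $a$ to $b$. Distances in $B(x,t)$ are unchanged, since they are less than $2t$ and all points of the ball are farther than $t$ from the two components. Both components meet $P$, so Lemma~\ref{L:order} applies.

By Proposition~\ref{P:fence}, each set $S\cap B(x,e(x))$ is $D_1$-factorable. Lemma~\ref{L:glue}(a) gives a $1$-Lipschitz map $f$ with $\|f[x,y]\|_*\ge\delta/C$ for all pairs in this case.

\smallskip
\noindent{\bf Case 2: pairs with $\delta>15e(x)$.} Put $t=\delta/15$, and let $g$ be the map of Lemma~\ref{L:face}. We claim that $|u[x,y]|>t$ or $\|g[x,y]\|_*>t$. Suppose not, and normalize $u(x)=0$.

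The value $t$ is not regular at $x$. After replacing $u$ by $-u$ if necessary, we find two tight paths which meet $B(x,t)$ and whose upper ends $p_1,p_2$ lie in different components of $\{u\ge2t\}$. Let $p_3$ be the lower end of $\gamma_x$. Then $d(x,p_i)\le|u(p_i)|+2t$, and hence $d(y,p_i)\le|u(p_i)|+3t$.

Choose geodesics from $x$ and from $y$ to each $p_i$. If $q$ lies on one of them at distance $l$ from its start, then
\begin{equation}\label{E:arm}
\sgn(u(p_i))\,u(q)\ge|u(p_i)|-d(q,p_i)\ge l-3t.
\end{equation}
Let $T_i$ be the union of the parts with $l\ge5t$ of the two geodesics to $p_i$. It is connected and contains $p_i$. By \eqref{E:arm}, $T_1$ and $T_2$ lie in different components of $\{u\ge2t\}$, and $T_3$ lies in $\{u\le-2t\}$. So the three sets are disjoint.

They also avoid the disjoint balls $B(x,5t)$ and $B(y,5t)$. Indeed, a point with $l\ge5t$ is outside the ball around its own start. If it were in the other ball, we would have $l>10t$ and $|u(q)|>7t$, whereas $|u|\le6t$ on both balls. Each $T_i$ is adjacent to both balls and to the new vertex joined to $P$. This gives a $K_{3,3}$ minor in a planar graph, which proves the claim.

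\smallskip
A multiple of $f\oplus g\oplus u$ is the required map.
\end{proof}

\section{Embedding planar graphs -- Proof of Theorem~\ref{T:main}}\label{S:planar}

By Lemma~\ref{L:transfer}, it suffices to prove the following.

\begin{theorem}\label{T:factor}
All planar metric graphs are $D_0$-factorable, for an absolute constant $D_0$.
\end{theorem}

We first treat graphs in which a small ball cannot cut off a large region.

\subsection{Graphs without deep pockets}

\begin{definition}
A metric graph $M$ with a base point $o$ has \emph{no deep pockets} if, whenever $0<400t\le d(x,o)$, each component of $M\setminus B(x,t)$ not containing $o$ lies in $B(x,400t)$.
\end{definition}

\begin{proposition}\label{P:nopocket}
Planar metric graphs with no deep pockets are $D_3$-factorable, for an absolute constant $D_3\ge5$.
\end{proposition}

\begin{proof}
Fix a finite set $S\subset M$. Let $\beta$ be the constant of Theorem~\ref{T:cover} for $q=5$, and let $\ep>0$ be a small absolute constant. The constants $C$ below do not depend on $\ep$.

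\smallskip
\noindent{\bf The bumps.} Let $A$ be a member of the cover at scale $r$, and put $O=\{\dist(\cdot,A)\ge r\}$. Subdivide so that $A$ and $O$ are subgraphs. Give each edge a new length $w$, between $\ep$ times its length and its length. Choose $w$ to minimize the total length, subject to the condition that all paths from $A$ to $O$ have $w$-length at least $r$. Call such a path \emph{critical} if its $w$-length is exactly $r$. By minimality, each edge on no critical path has been shortened by the full factor $\ep$.

Let $u$ be the $w$-distance from $A$, and let $\ph$ be the truncation of $2-3u/r$ to $[0,1]$. It is $3/r$-Lipschitz, equals $1$ on $A$, and vanishes on $O$. So these functions form a $\beta$-system.

Let $Z_\ph$ be the set of points on critical paths at which $r/3\le u\le2r/3$. If there is no critical path, let $Z_\ph$ be any single point. Put $e_\ph=\dist(\cdot,Z_\ph)/2$. Outside $Z_\ph$ the function $\ph$ is locally $3\ep/r$-Lipschitz. Geodesics between points of $B(x,e_\ph(x))$ avoid $Z_\ph$. Hence
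\begin{equation}\label{E:flat2}
\ph\ \text{ is }\ 3\ep/r_\ph\text{-Lipschitz on every ball }B(x,e_\ph(x)).
\end{equation}

\smallskip
\noindent{\bf The steep sets.} Let $\rho$ be a gauge with $\rho(o)=0$, and let $\W$ be the Whitney family of $\lambda=\rho/(2\beta+2)$. We claim that $Z_\ph$ is $C/\ep$-factorable for each $\ph\in\W$. We may assume that there are critical paths. Then $Z_\ph$ lies in the closure of $U_\ph$, so $\diam Z_\ph\le\beta r$, where $r=r_\ph$.

Let $x\in Z_\ph$ and $t=r/4000$. By \eqref{E:W}, $r<2\lambda(x)\le d(x,o)$. Let $O_x$ be the component of $M\setminus B(x,t)$ containing $o$, and let $V=M\setminus O_x$. The set $V$ is open and connected. It lies in $B(x,r/10)$, because there are no deep pockets. Complete $V$ to a metric graph $N$ by giving a separate endpoint to each edge end which leads into $O_x$. The set $P$ of these new leaves is cofacial, as one sees by contracting $O_x$.

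Let $z\in Z_\ph\cap B(x,t/2)$. The ends of a critical path through $z$ are at distance at least $r/3$ from $z$, so they lie outside $V$. Follow this path from $z$ in both directions until it leaves $V$. We obtain a path with ends in $P$ which is $u$-tight in $N$ for the lengths $w$. On $B(x,t/2)$ the $w$-metric of $N$ lies between $\ep d$ and $d$, since geodesics of $M$ between points of this ball stay in $B(x,t)$. By Proposition~\ref{P:tight}, the set $Z_\ph\cap B(x,t/2)$ is $D_2/\ep$-factorable. Lemma~\ref{L:glue}(a), with the constant gauge $t/2$, proves the claim.

Apply Lemma~\ref{L:glue}(b) to points of $Z_\ph$ nearest to the points of $S$. We obtain $1$-Lipschitz maps $f_\ph:M\to E$ satisfying \eqref{E:sep} with $\Lambda=C/\ep$. Let $G_\ph$ and $\tau$ be as in Lemma~\ref{L:step}.

\smallskip
\noindent{\bf The iteration.} Call $(F,\rho)$ admissible if $\rho(o)=0$, the map $F$ is $1$-Lipschitz on each ball $B(x,\rho(x))$, and all values of $F$ vanish on a common nondegenerate interval $J\subset[0,1]$. We start with $F_0=0$. Given an admissible pair, put $F^+=F$ on $\{\rho=0\}$, and elsewhere
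\[F^+=\sum_{\ph\in\W}\psi_\ph F(z_\ph)+\ep\bigoplus_{\ph\in\W}G_\ph,\]
where the direct sum is placed in the left half of $J$.

By \eqref{E:W}, $\|F[z_\ph,x]\|\le\rho(x)$ for $\ph\in\W(x)$. This gives (I1). For $y,y'\in B_x$ we have
\[F^+[y,y']=\sum_{\ph\in\W(x)}\psi_\ph[y,y']\,F[z_\ph,x]+\ep\bigoplus_{\ph\in\W(x)}G_\ph[y,y'].\]
By \eqref{E:psi}, $F^+$ is $C$-Lipschitz on $B_x$, which gives (I2). By Lemma~\ref{L:step}(a), \eqref{E:flat2}, and \eqref{E:psi}, it is $C\ep$-Lipschitz on $B(x,\tau(x))$. Fix $\ep$ so that $C\ep\le1$. Then $(F^+,\kappa\tau)$ is admissible for $0<\kappa\le1$. Finally $\|F^+[x,y]\|_*\ge\ep\|G_\ph[x,y]\|_*$ for all $\ph$, so (I3) follows from Lemma~\ref{L:step}(b). Lemma~\ref{L:iter} completes the proof.
\end{proof}

\subsection{Cutting off the pockets}

Let $M$ be any planar metric graph. After subdividing and adding very long edges, which changes no distances, we may assume that it is simple and $2$-connected. Fix $o\in M$ and put $h=d(\cdot,o)$.

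A \emph{cap} of \emph{level} $s>0$ is a component $Q$ of $\{h\ge s\}$. We write $s(Q)=s$, and call the finite set $b(Q)=Q\cap\{h=s\}$ its \emph{base}. Any two caps are nested or disjoint. A path can enter or leave $Q$ only through its base. A geodesic from $x\in Q$ to $o$ reaches $b(Q)$ after length $h(x)-s(Q)$. Geodesics to $o$ from points outside $Q$ avoid $Q$, so $(M\setminus Q)\cup b(Q)$ is connected.

For each $r\in2^\Z$ let $\Gamma_r$ be a uniformly random translate of $r\Z$. A cap $Q$ is \emph{$r$-marked} if $s(Q)\in\Gamma_r$, $s(Q)\ge3r$, and $Q$ lies in a cap $\widehat Q$ with
\[r\le s(Q)-s(\widehat Q)\le2r,\qquad\diam b(\widehat Q)\le r.\]
A cap is \emph{marked} if it is $r$-marked for some $r$.

There are only finitely many marked caps. To see this, it suffices to exclude values of $r$ much smaller than the shortest edge. For such $r$, the set $b(\widehat Q)$ spans a segment or a star lying within $r/2$ of $b(\widehat Q)$. Its complement is connected, since $M$ is $2$-connected. But $b(\widehat Q)$ separates $Q$ from $o$, and both are at distance at least $r$ from it.

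Let $Q$ be a marked cap or $M$ itself, with $s(M)=0$. The \emph{children} of $Q$ are the maximal marked caps properly contained in $Q$. Form the planar metric graph $M_Q$ by contracting each child to a point and, if $Q\ne M$, contracting $(M\setminus Q)\cup b(Q)$ to a point $o_Q$. Put $o_M=o$. Let $d_Q(x,y)$ be the distance between the images of $x$ and $y$ in $M_Q$. After subdivision, each edge of $M$ survives in exactly one $M_Q$. Hence
\begin{equation}\label{E:sum}
\sum_Qd_Q(x,y)\le d(x,y).
\end{equation}
We define $h$ on $M_Q$ by giving each contracted point the level of the corresponding cap. Then $h-s(Q)$ is the distance from $o_Q$.

A \emph{chain} is a finite sequence of paths in $M$ in which the end of each path and the start of the next lie in the base of one marked cap. We say that the chain \emph{jumps} at this cap. Its length is the total length of the paths. A path in $M_Q$ lifts to a chain of the same length, where a contracted endpoint may be lifted to any point of the corresponding base.

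\begin{lemma}\label{L:chain}
Suppose that a chain of length $l$ joins $x$ to $y$, and that each cap at which it jumps is $r$-marked for some $r\le R$. Then $d(x,y)\le4l+5R$.
\end{lemma}

\begin{proof}
For each jump choose such an $r$ and a corresponding cap $\widehat Q$. Let $\widehat Q_1,\dots,\widehat Q_m$ be the maximal ones among these caps, with parameters $r_1,\dots,r_m$. They are disjoint, and each jump takes place inside one of them.

Jumps preserve $h$. So if $x\notin\widehat Q_i$, the chain climbs at least $r_i$ inside $\widehat Q_i$. At most one of these caps contains $x$, and therefore $\sum r_i\le l+R$. If $x$ or $y$ lies in $\widehat Q_i$, then it is within $l+2R$ of $b(\widehat Q_i)$.

Follow the chain. On reaching a cap $\widehat Q_i$, replace the part up to the last visit to this cap by a geodesic, and continue. The ends of each replaced part lie in $b(\widehat Q_i)\cup\{x,y\}$. We obtain a path of length at most $l+(l+R)+2(l+2R)$.
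\end{proof}

\begin{lemma}\label{L:pieces}
Each $M_Q$, with the base point $o_Q$, has no deep pockets.
\end{lemma}

\begin{proof}
Let $400t\le d_Q(x,o_Q)$, and let $V$ be a component of $M_Q\setminus B(x,t)$ not containing $o_Q$. A geodesic from $v\in V$ to $o_Q$ meets $B(x,t)$. Hence
\begin{equation}\label{E:pocket}
d_Q(v,x)<h(v)-h(x)+2t\qquad(v\in V).
\end{equation}
Put $s=h(x)+t$, so that $s\ge400t$. By \eqref{E:pocket}, it suffices to show that $h\le s+336t$ on $V$.

Suppose not. Lift a point of $V$ where this fails to a point $z\in M$ of the same height. Since $z$ is uncontracted or lies in the base of a child,
\begin{equation}\label{E:nomark}
z\text{ lies in no marked cap whose level is in }(s(Q),\,s+336t].
\end{equation}
Let $Q_0$ be the cap of level $s$ containing $z$. By \eqref{E:nomark}, each child of $Q$ meeting $Q_0$ has level greater than $s$. So the image of $Q_0$ in $M_Q$ is a connected subset of $\{h\ge s\}$. It avoids $B(x,t)$, and hence lies in $V$. By \eqref{E:pocket}, the images of the points of $b(Q_0)$ are within $3t$ of $x$. Thus any two points of $b(Q_0)$ are joined by a chain of length at most $6t$ which jumps only at children of $Q$.

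Suppose that one of these children, say $Q'$, is $r$-marked with $r>12t$. Since $|s(Q')-s|\le6t$, the corresponding cap $\widehat{Q'}$ has level less than $s-6t$. The chain, the caps at which it jumps, and $Q_0$ together form a connected subset of $\{h\ge s-6t\}$. This set therefore lies in $\widehat{Q'}$. But then the cap of level $s(Q')$ containing $z$ is also $r$-marked, contrary to \eqref{E:nomark}.

Lemma~\ref{L:chain} now gives $\diam b(Q_0)\le84t$. Choose $r\in2^\Z\cap[84t,168t)$ and $s'\in\Gamma_r\cap[s+r,s+2r]$. Then $s'\ge3r$, so the cap of level $s'$ containing $z$ is $r$-marked. This contradicts \eqref{E:nomark}.
\end{proof}

\subsection{Assembling the pieces}

Let $m(x,y)$ be the largest level of a cap containing both $x$ and $y$, or $0$ if there is none. Put
\[d_T(x,y)=h(x)+h(y)-2m(x,y).\]
The caps, together with $M$, form a finite metric tree when ordered by inclusion and parametrized by level. The function $d_T$ is the distance in this tree between the smallest caps containing $x$ and $y$. It is therefore $5$-factorable by Lemma~\ref{L:face}. Every path from $x$ to $y$ descends to height at most $m(x,y)$, so $d_T\le d$.

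\begin{lemma}\label{L:prob}
For all $x,y\in M$, with probability at least $3/5$ there is a $Q$ such that $d_Q(x,y)+d_T(x,y)\ge\delta/100$.
\end{lemma}

\begin{proof}
Let $\delta>0$. The probability that some $\Gamma_r$ with $r>\delta/10$ comes within $\delta/100$ of $h(x)$ is at most $\sum_{r>\delta/10}\delta/(50r)\le2/5$. Suppose that this does not happen. Then no chain of length at most $\delta/100$ joins $x$ to $y$, since Lemma~\ref{L:chain} would give $\delta\le\delta/25+\delta/2$.

Let $Q$ be the smallest marked cap containing $x$ and $y$, or $M$ if there is none. If $x$ lies in a child of $Q$, descend from $x$ to the base of this child, and do the same for $y$. Such a child contains only one of the two points, so its level exceeds $m(x,y)$. The descents thus have total length at most $d_T(x,y)$. Together with a lifted geodesic of $M_Q$, they form a chain from $x$ to $y$ of length at most $d_Q(x,y)+d_T(x,y)$.
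\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:factor}]
Let $S\subset M$ be finite. By the law of large numbers, there are finitely many choices of the grids $(\Gamma_r)$ such that each pair in $S$ satisfies the conclusion of Lemma~\ref{L:prob} for at least half of them. For each choice, all the graphs $M_Q$ are $D_3$-factorable by Lemma~\ref{L:pieces} and Proposition~\ref{P:nopocket}. Take the direct sum of the resulting maps on $S$ and the map for $d_T$. It is $2$-Lipschitz by \eqref{E:sum}. The mixture $f$ of these sums is $2$-Lipschitz and satisfies $\|f[x,y]\|_*\ge\delta/(400D_3)$. So we may take $D_0=800D_3$.
\end{proof}

\section{Surfaces and apices -- Proof of Theorem~\ref{T:genus}}

The graphs in question have no $K_q$ minor for some $q=q(g,k)$, so Lemma~\ref{L:glue}(c) applies to them. By Lemma~\ref{L:transfer}, it suffices to show that their metric graphs $M$ are factorable with a constant depending only on $g$ and $k$.

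Let $Z\subset M$ be closed and $R=\dist(x,Z)>0$. Geodesics between points of $B(x,R/3)$ stay in $B(x,2R/3)$. So $B(x,R/3)$ is isometric to a subset of a connected subgraph of $M\setminus Z$, taken with its own path metric.

First let $k=0$, and suppose that $M$ is not planar. Embed $M$ cellularly in a surface of Euler genus at most $g$, and take a shortest path spanning tree with root $o$. We use the tree-cotree decomposition \cite{Epp03}: there are at most $g$ edges which, together with the tree paths from $o$ to their ends, cut the surface into a disc. These tree paths are geodesics $\gamma_1,\dots,\gamma_m$ with $m\le2g$. If $Z$ is their union, then all subgraphs of $M\setminus Z$ are planar. For $x\in\gamma_j$ and any $y$,
\[d(x,y)\le|d(x,o)-d(y,o)|+2\dist(y,\gamma_j).\]
So the functions $d(\cdot,o)$ and $\dist(\cdot,\gamma_j)$ show that $Z$ is $3(2g+1)$-factorable. Theorem~\ref{T:factor} and Lemma~\ref{L:glue}(c) give the result for $k=0$.

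In general, let $Z$ be the set of deleted vertices, which we may assume to be nonempty. The distances to its points show that it is $k$-factorable. Subgraphs of $M\setminus Z$ have Euler genus at most $g$, since the remnants of the edges at $Z$ are pendant or isolated arcs. The case $k=0$ and one more application of Lemma~\ref{L:glue}(c) complete the proof.\qed

\end{document}
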